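\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{microtype}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\NP}{\textsf{NP}}
\newcommand{\opt}{\operatorname{opt}}
\newcommand{\Mix}{\operatorname{Mix}}
\newcommand{\Select}{\operatorname{Select}}
\newcommand{\simv}{\operatorname{sim}}
\newcommand{\umim}{\operatorname{umim}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\MWIS}{\textsc{Maximum Weight Independent Set}}

\title{Computing Independent Sets without Decompositions:\\
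From Tree-Independence Number to One-Sided Mim-Width}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
One-sided mim-width (o-mim-width) is a common generalization of tree-independence number and mim-width.
Bergougnoux, Korhonen, and Razgon [WG 2023] showed that maximum weight independent set and feedback vertex set are solvable in polynomial time when a branch decomposition of bounded o-mim-width is part of the input.
They left open whether independent set remains tractable when only the graph is given.

We prove that it does.
We give a deterministic $n^{\OO(k^6)}$-time algorithm for maximum weight independent set on $n$-vertex graphs of o-mim-width at most $k$ that neither receives nor computes a decomposition.
The same bound follows for weighted feedback vertex set.
We also obtain polynomial-time algorithms for maximum weight induced $d$-degenerate subgraph and list $q$-coloring, for fixed $k$, $d$, and $q$.

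The algorithm for independent set is correct on all graphs of sim-width at most $k$.
For fixed $k$, its running time is polynomial in $n$ and in the ranks of the cuts of an unknown decomposition.
This gives polynomial time also when sim-width and VC-dimension are bounded, and time $n^{\OO(\log n)}$ when only sim-width is bounded.
\end{abstract}

\section{Introduction}

An algorithm based on a width parameter usually has two stages: it finds a decomposition of small width, and then it runs dynamic programming on it.
For treewidth and clique-width both stages are well understood.
For more general parameters, the first stage is the bottleneck.

A case where this bottleneck has been removed is the \emph{tree-independence number}, introduced by Yolov~\cite{Yolov} and by Dallard, Milani\v{c}, and \v{S}torgel~\cite{DMS}.
It is the least $k$ for which the graph has a tree decomposition with no independent set of size $k+1$ in any bag.
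Improving on~\cite{Yolov}, Dallard, Fomin, Golovach, Korhonen, and Milani\v{c}~\cite{DFGKM} gave an $8$-approximation running in time $2^{\OO(k^2)}n^{\OO(k)}$.
Hence \MWIS{} is solvable in polynomial time on graphs of bounded tree-independence number, given only the graph.
They concluded by asking how general a width parameter with polynomial-time consequences for this problem can be.

The natural candidates measure induced matchings across the cuts of a branch decomposition.
They differ in which edges are taken into account when deciding whether a matching is induced.
\emph{Mim-width}~\cite{Vatshelle} ignores the edges inside both sides of the cut, \emph{o-mim-width}~\cite{BKR} ignores the edges inside one side, and \emph{sim-width}~\cite{KKST} ignores none.
Thus o-mim-width lies between sim-width and mim-width.
It is also at most the tree-independence number~\cite{BKR}.
In particular, it is bounded on chordal graphs, on permutation graphs, and on graphs of bounded clique-width.

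Bergougnoux, Korhonen, and Razgon~\cite{BKR} solved \MWIS{} and \textsc{Feedback Vertex Set} in time $n^{\OO(k)}$, given a decomposition of o-mim-width $k$.
However, no polynomial-time algorithm is known that finds a decomposition of bounded width whenever one exists.
They therefore stated as an open problem whether independent set can be solved in polynomial time on graphs of bounded mim-width and, more generally, of bounded o-mim-width.

\paragraph{Our results.}
We answer this question in the more general form.
Throughout, weights are positive integers written in binary, and running times omit a factor polynomial in their length.

\begin{theorem}\label{thm:main}
There is a deterministic algorithm that, given an integer $k\ge1$ and a vertex-weighted $n$-vertex graph $G$ of o-mim-width at most $k$, finds a maximum weight independent set of $G$ in time $n^{\OO(k^6)}$.
\end{theorem}

Theorem~\ref{thm:main} is a special case of a result on sim-width.
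For a cut $(A,\overline A)$, consider the real matrices with rows indexed by the independent subsets $I$ of $A$ and columns indexed by the independent subsets $J$ of $\overline A$, in which the entry $(I,J)$ is nonzero exactly when $I\cup J$ is independent.
The \emph{independence rank} $\rk(A)$ is the least rank of such a matrix.

\begin{theorem}\label{thm:general}
There is a deterministic algorithm that, given an integer $k\ge1$ and a vertex-weighted $n$-vertex graph $G$ of sim-width at most $k$, finds a maximum weight independent set of $G$.
If $G$ has a branch decomposition of sim-width at most $k$ in which every cut has independence rank at most $r$, then the algorithm runs in time $n^{\OO(k^6)}r^{\OO(k^4)}$.
\end{theorem}

The algorithm is given neither the decomposition nor $r$.
Elementary bounds on the independence rank yield Theorem~\ref{thm:main} and the following corollary.
The VC-dimension of a graph is that of its family of open neighborhoods.

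\begin{corollary}\label{cor:sim}
On graphs of sim-width at most $k$, \MWIS{} can be solved without a decomposition in time $n^{\OO(k^6+k^5\log n)}$.
If in addition the VC-dimension is at most $c\ge 1$, then the running time is $n^{\OO(k^6+ck^5\log(2ck))}$.
\end{corollary}

Several other problems reduce to independent set while keeping the o-mim-width bounded.

\begin{corollary}\label{cor:problems}
On graphs of o-mim-width at most $k$, \textsc{Weighted Feedback Vertex Set} can be solved without a decomposition in time $n^{\OO(k^6)}$.
For fixed $k$, $d$, and a fixed loopless graph $F$, one can also find in polynomial time a maximum weight induced $d$-degenerate subgraph, and a maximum weight induced subgraph that has a list homomorphism to $F$.
\end{corollary}

The last problem includes \textsc{List $q$-Coloring} and \textsc{Weighted Odd Cycle Transversal}.

\paragraph{Previous work.}
Dynamic programming on a given decomposition of bounded mim-width goes back to~\cite{BV,BTV,Vatshelle}.
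Bergougnoux, Bonnet, and Duron~\cite{BBD} showed that it is \NP-hard to distinguish linear mim-width at most $1211$ from sim-width at least $1216$.
Thus exact computation of each of the three parameters is hard already for constant width; see~\cite{DLN} for hardness at smaller values.
Without a decomposition, the best previous bound that we know of for these parameters is the $n^{\OO(k\log^2n)}$-time algorithm of~\cite{BKR} for sim-width $k$.
Theorem~\ref{thm:main} makes this polynomial for o-mim-width.
It also extends the polynomial-time solvability obtained in~\cite{DFGKM,Yolov} for tree-independence number, although with a larger exponent.

Some of our ingredients are known.
Combining two independent sets by solving the bipartite instance on their union is the optimized crossover used in heuristics by Balas and Niehaus~\cite{BN} and by Aggarwal, Orlin, and Tai~\cite{AOT}.
We add the vertices one at a time, as in iterative compression~\cite{RSV}, which is also used in~\cite{DFGKM}.
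Representing a neighborhood across a cut by few vertices is standard~\cite{BV,BKR}.
The independence rank is an instance of nondeterministic rank~\cite{deWolf}, and we use it through the rank bound for fooling sets~\cite{DHS}.
Our new ingredients are a rule for discarding solutions that does not refer to any cut, and the proof that this rule is both safe and effective.

Section~\ref{sec:overview} outlines the proof and Section~\ref{sec:prelim} fixes notation.
We prove Theorem~\ref{thm:general} in Section~\ref{sec:algorithm} and derive the other results in Section~\ref{sec:consequences}.
Section~\ref{sec:conclusion} discusses what remains open.

\section{Overview}\label{sec:overview}

\subsection{Outline of the algorithm}

The algorithm keeps a pool of independent sets and alternates two operations.
In the first, it takes two sets, deletes some vertices from their union, and solves the remaining bipartite instance.
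The deleted set ranges over a family of size $n^{\OO(k^6)}$, and we call its complement a \emph{container}.
In the second operation, it compares the new sets that lie in a common container.
A set $J$ is rejected if another set $J'$ is heavier than $J$ on more than $K=\OO(k^2)$ connected components of $G[J\sd J']$.

Two sets that survive in the same container differ in at most $2K$ components.
We show that a graph with a decomposition of small independence rank has no large family with this property.
This bounds the running time.

\subsection{Outline of the correctness proof}

Fix a decomposition, for the analysis only.
We want the pool to contain a superset of each partial solution that dynamic programming would compute.
Such a partial solution $S$ is the optimum on one side $A$ of a cut, subject to avoiding the neighbors of a set $C$ on the other side.
A superset of $S$ is easily obtained from supersets of the partial solutions on the two parts of $A$.
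The difficulty is that this superset may be rejected, for two reasons.

First, $S$ may be improvable in many places by vertices of $A$ that have a neighbor in $C$.
We call these vertices \emph{intruders}.
They need not be dominated by a bounded number of vertices of $C$.
However, if two intruders have no common neighbor in $S$, then we may delete their common neighborhood without harming $S$.
An extremal choice of $\OO(k^2)$ intruders, together with $\OO(k^2)$ vertices of $C$, gives a container in which only $\OO(k^2)$ simultaneous improvements remain.

Second, the part of the superset outside $A$ may be far from optimal.
We replace it by the best extension of $S$ within the container.
This extension must itself be available in the pool, so we design the container in such a way that the extension is again a partial solution, now for the side $\overline A$.
If $A$ contains the most recently added vertex, then $\overline A$ does not, and its partial solutions were found earlier.

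The vertices that describe the container become part of the description of this new partial solution.
To keep descriptions bounded, we maintain that these vertices induce a graph of bounded chromatic number, and we discard most of one color class whenever we pass from $A$ to $\overline A$.

\paragraph*{Comparison to the algorithm for tree-independence number.}
The algorithm of~\cite{DFGKM} finds approximate separators by branching and linear programming, and it outputs a decomposition.
Our algorithm never searches for a separator.
What it carries from one induced subgraph to the next is a collection of solutions.

\section{Preliminaries}\label{sec:prelim}

Let $G=(V,E)$ be a graph with $V=\{v_1,\dots,v_n\}$ and $n\ge2$.
Write $V_i=\{v_1,\dots,v_i\}$ and $\overline A=V\setminus A$.
The open neighborhood of $v$ is $N(v)$.
For $X\subseteq V$, let $\Gamma(X)=\bigcup_{x\in X}N(x)$; note that $\Gamma(X)$ may intersect $X$.
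We identify connected components with their vertex sets.

Replacing each weight $w(v_i)$ by $2^nw(v_i)+2^{i-1}$, we may assume that distinct subsets of $V$ have distinct weights.
An optimum for the new weights is also an optimum for the old ones.
We denote by $\opt(X)$ the unique maximum weight independent subset of $X$.
If $X$ is a union of two independent sets, then $\opt(X)$ can be computed in polynomial time by a minimum cut computation.

A \emph{branch decomposition} of $G$ is a tree whose internal nodes have degree three and whose leaves are the vertices of $G$.
Each edge of the tree defines a cut $(A,\overline A)$, and we call both $A$ and $\overline A$ \emph{sides}.
Every side with at least two vertices is a disjoint union of two sides, and so is $V$.

Let $\umim(A)$ be the largest $m$ for which there are pairwise nonadjacent vertices $a_1,\dots,a_m\in A$ and vertices $b_1,\dots,b_m\in\overline A$ such that $a_ib_j\in E$ if and only if $i=j$.
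Define $\simv(A)$ in the same way, requiring also that $b_1,\dots,b_m$ be pairwise nonadjacent.
The \emph{sim-width} of a decomposition is the maximum of $\simv(A)$ over its sides.
Its \emph{o-mim-width} is the maximum of $\min\{\umim(A),\umim(\overline A)\}$, which is at least its sim-width.
The corresponding widths of $G$ are the minima over all decompositions.

\begin{lemma}\label{lem:dom}
Let $\simv(A)\le k$, and let $X\subseteq A$ and $Y\subseteq\overline A$ be independent.
There is $X_0\subseteq X$ with $|X_0|\le k$ and $\Gamma(X_0)\cap Y=\Gamma(X)\cap Y$.
\end{lemma}

\begin{proof}
Take $X_0$ inclusion-minimal subject to the equality.
Every vertex of $X_0$ has a neighbor in $Y$ that has no other neighbor in $X_0$.
These pairs form an induced matching across the cut.
\end{proof}

\section{An algorithm for graphs of bounded sim-width}\label{sec:algorithm}

In this section we prove Theorem~\ref{thm:general}.
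We fix a branch decomposition in which every side $A$ has $\simv(A)\le k$ and $\rk(A)\le r$.
It is used only in the analysis.
We use the constants
\begin{gather*}
t=3k+1,\qquad K=6k^2+4k,\qquad f=4kt,\qquad \chi=f+2k,\\
s_1=\chi^2f,\qquad s_2=\chi(\chi+1)f,\qquad p=s_2+f+2kt^2+8kK=\OO(k^6).
\end{gather*}

A \emph{basic set} is a singleton or a set $N(u)\cap N(v)$, where possibly $u=v$.
A \emph{container of order $h$} is the complement of a union of at most $h$ basic sets.
Let $\UU$ be the family of containers of order $p$.
Then $|\UU|=n^{\OO(k^6)}$.
For a family $\FF$ of independent sets, define
\[
\Mix(\FF)=\{\opt((M\cup M')\cap U): M,M'\in\FF,\ U\in\UU\}.
\]
Since $V\in\UU$, we have $\FF\subseteq\Mix(\FF)$.

\begin{definition}
Let $J$ and $J'$ be independent sets.
We say that $J'$ \emph{wins} a component $X$ of $G[J\sd J']$ against $J$ if $w(X\cap J')>w(X\cap J)$.
We say that $J$ is \emph{resilient in} $W\subseteq V$ if $J\subseteq W$ and no independent set $J'\subseteq W$ wins more than $K$ components against $J$.
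\end{definition}

If $J$ is resilient in $W$ and $J\subseteq W'\subseteq W$, then $J$ is resilient in $W'$.

\subsection{Families whose members differ in few components}

We start with the lemma that bounds the size of the pool.

\begin{lemma}\label{lem:packing}
Let $m\ge1$, and let $\FF$ be a family of independent sets such that $G[J\sd J']$ has at most $m$ components for all $J,J'\in\FF$.
Then $|\FF|\le(nr)^{\OO(m^2)}$.
\end{lemma}

\begin{proof}
Subdivide an edge of the decomposition and root the tree at the new node.
The rooted tree has $2n-1$ nodes.
Let $L_x$ be the set of leaves below a node $x$.
Assume $\FF\ne\emptyset$, and put
\[
\theta=4(m+1)(2n)^{m+1}r^{2m+2}.
\]
Call $J\in\FF$ \emph{rare on} $Z\subseteq V$ if at most $|\FF|/\theta$ members $J'\in\FF$ satisfy $J'\cap Z=J\cap Z$.
For a fixed $Z$, the members that are not rare on $Z$ have fewer than $\theta$ distinct intersections with $Z$.

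We assign a sequence of nodes to each $J\in\FF$.
Having chosen $x_1,\dots,x_{j-1}$, put $E_{j-1}=L_{x_1}\cup\dots\cup L_{x_{j-1}}$, and let $x_j$ be a deepest node such that $J$ is rare on $Z_j=L_{x_j}\setminus E_{j-1}$.
We stop when there is no such node or when $m+1$ nodes have been chosen.
The sets $Z_j$ are pairwise disjoint and are determined by the sequence.

Suppose that the sequence of $J$ has length $\ell\le m$.
If $x_j$ is a leaf, then $|Z_j|\le1$.
Otherwise, the children of $x_j$ divide $Z_j$ into two sets, and $J$ is rare on neither.
Also, $J$ is not rare on $V\setminus E_\ell$, since the root could not be chosen next.
Thus the sequence determines a partition of $V$ into at most $2m+1$ parts, and on each part there are at most $\theta$ possibilities for $J$.
Hence at most $(2n)^m\theta^{2m+1}$ members have sequences of length at most $m$.
This number is $(nr)^{\OO(m^2)}$, so it suffices to show that fewer than half of the members have sequences of length $m+1$.

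Suppose otherwise.
Then at least $|\FF|/(2(2n)^{m+1})$ members share one sequence $x_1,\dots,x_{m+1}$.
Each of them agrees on some $Z_j$ with at most $(m+1)|\FF|/\theta$ members, itself included.
Choosing greedily, we obtain a subfamily $\FF'$ of size at least $2r^{2m+2}$ in which any two members differ on every $Z_j$.

For each $j$ such that $x_j$ is not the root, let $M_j$ be a matrix witnessing $\rk(L_{x_j})\le r$.
Define a matrix $H$ indexed by $\FF'\times\FF'$ by taking the product over these $j$:
\[
H[J,J']=\prod_j M_j[J\cap L_{x_j},\,J'\setminus L_{x_j}]\cdot M_j[J'\cap L_{x_j},\,J\setminus L_{x_j}].
\]
Rank is submultiplicative under entrywise products, so $H$ has rank at most $r^{2m+2}<|\FF'|$.
All diagonal entries of $H$ are nonzero.
Hence $H[J,J']\ne0$ for some distinct $J,J'\in\FF'$.

Every edge of $G[J\sd J']$ has one end in $J$ and the other in $J'$.
As $H[J,J']\ne0$, no such edge leaves any $L_{x_j}$, and so no such edge leaves any $Z_j$.
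Each $Z_j$ meets $J\sd J'$ and therefore contains a component of $G[J\sd J']$.
This gives $m+1$ components, a contradiction.
\end{proof}

\subsection{Recovering a resilient set from two independent sets}

Next we show that a resilient set can be extracted from a bipartite graph that contains it.
The proof is the usual greedy argument for packing and covering along a tree.

\begin{lemma}\label{lem:extract}
Let $W$ be a union of two independent sets, and let $J$ be resilient in $W$.
Then $J=\opt(W\cap U)$ for some container $U$ of order $8kK$.
\end{lemma}

\begin{proof}
Partition $W$ into independent sets $W_1$ and $W_2$.
For $c\in\{1,2\}$, a \emph{$c$-gain} is a connected set $X\subseteq W$ such that
\[
X\setminus J\subseteq W_c,\qquad X\cap J=J\cap\Gamma(X\setminus J),\qquad w(X\setminus J)>w(X\cap J).
\]
If an independent set $J'\subseteq W$ wins a component $X$ against $J$, then $X$ is a $1$-gain or a $2$-gain.
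Here the first condition holds because a connected bipartite graph has a unique bipartition.

By the first two conditions, no edge joins two disjoint $c$-gains.
Hence, if $X_1,\dots,X_h$ are pairwise disjoint $c$-gains, then $J\sd(X_1\cup\dots\cup X_h)$ is independent and wins $h$ components against $J$.
Thus $h\le K$.

Fix $c$.
For a side $A$, apply Lemma~\ref{lem:dom} to the pairs $(J\cap A,W_c\setminus A)$ and $(J\setminus A,W_c\cap A)$.
We get $Q_A\subseteq J$ of size at most $2k$ such that every vertex of $W_c$ with a neighbor in $J$ across the cut has a neighbor in $Q_A$.
A $c$-gain $X$ that meets both $A$ and $\overline A$ contains such a vertex in $X\setminus J$, together with all its neighbors in $J$.
So $X$ meets $Q_A$.

We construct a set $Q_c$ meeting all $c$-gains, starting from $Q_c=\emptyset$.
While some $c$-gain is disjoint from $Q_c$, choose an inclusion-minimal set $A$, among the sides and $V$, that contains such a gain $X$.
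If $|A|=1$, add $A$ to $Q_c$.
Otherwise, write $A$ as a disjoint union of sides $A_1,A_2$, and add $Q_{A_1}\cup Q_{A_2}$ to $Q_c$.
After this step, every $c$-gain disjoint from $Q_c$ is disjoint from $A$.
In the second case, this is because such a gain is not contained in $A_1$ or $A_2$, by minimality, and crosses neither of the two cuts.
Thus the gains $X$ chosen in different steps are disjoint.
There are at most $K$ steps, and $|Q_c|\le4kK$.

Let $Q=Q_1\cup Q_2$ and $U=V\setminus\big((Q\setminus J)\cup\Gamma(Q\cap J)\big)$.
This is a container of order $8kK$, and it contains $J$.
Suppose that an independent set $J'\subseteq W\cap U$ is heavier than $J$.
Then $J'$ wins some component $X$, and $X$ contains a vertex $u\in Q$.
If $u\notin J$, then $u\in J'$.
If $u\in J$, then $u$ has a neighbor in $J'$.
Both cases contradict $J'\subseteq U$.
\end{proof}

\subsection{Subproblems and their solutions}

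We now define the partial solutions that the pool has to cover.
There may be exponentially many subproblems, but the algorithm does not enumerate them.

\begin{definition}\label{def:sub}
A \emph{subproblem} is a triple $(A,C,R)$, where $A$ is a side, $C\subseteq\overline A$ is an independent set, $R\subseteq V$, and
\begin{enumerate}
\item[(a)] every vertex of $C$ has at most $2k$ neighbors in $R$,
\item[(b)] $G[R]$ has a proper coloring with $\chi$ colors, and
\item[(c)] $|R\cap A|\le s_1$ and $|R|\le s_2$.
\end{enumerate}
For $0\le i\le n$, its \emph{$i$-solution} is $\opt\big((A\cap V_i)\setminus\Gamma(C\cup R)\big)$.
\end{definition}

\begin{lemma}\label{lem:combine}
Let $S$ be the $i$-solution of a subproblem $(A,C,R)$.
\begin{enumerate}
\item[(i)] If $A$ is a disjoint union of sides $A_1,A_2$, then for $j\in\{1,2\}$ the set $S\cap A_j$ is the $i$-solution of a subproblem with side $A_j$.
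\item[(ii)] If $M,M'\subseteq V_i$ are independent and $S\subseteq M\cup M'$, then some member of $\Mix(\{M,M'\})$ contains $S$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) No vertex of $S$ has a neighbor in $C\cup R$, so $(A_1,C\cup(S\cap A_2),R)$ is a subproblem.
The set $S\cap A_1$ is feasible for it.
A heavier feasible set could replace $S\cap A_1$ in $S$, contradicting the optimality of $S$.
The case of $A_2$ is symmetric.

(ii) Let $W=M\cup M'$.
Applying Lemma~\ref{lem:dom} separately to $M$ and $M'$, we find $C_0\subseteq C$ and $S_0\subseteq S$, each of size at most $2k$, such that
\[
\Gamma(C)\cap W\cap A\subseteq\Gamma(C_0)
\qquad\text{and}\qquad
\Gamma(S)\cap W\cap\overline A\subseteq\Gamma(S_0).
\]
Put $U=V\setminus\Gamma(R\cup C_0\cup S_0)$ and $L=\opt(W\cap U)$.
Then $U\in\UU$ and $S\subseteq U$.
The set $S\cup(L\setminus A)$ is an independent subset of $W\cap U$, so $w(L\cap A)\ge w(S)$.
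On the other hand, $L\cap A\subseteq(A\cap V_i)\setminus\Gamma(C\cup R)$.
By the uniqueness of the optimum, $L\cap A=S$.
\end{proof}

\subsection{From partial solutions to resilient sets}

The following lemma is the main step of the proof.
It extends any partial solution to a resilient set by adding a partial solution for the opposite side.

\begin{lemma}\label{lem:complete}
Let $S$ be the $i$-solution of a subproblem $(A,C,R)$.
There are a container $U$ of order $p-8kK$ and a subproblem $(\overline A,S,R')$, with $i$-solution $S'$, such that $S\cup S'$ is resilient in $U\cap V_i$.
\end{lemma}

\begin{proof}
Fix a proper $\chi$-coloring of $G[R]$.
Let $R_0$ be a largest color class of its restriction to $R\setminus A$, and put
\[
R_1=R\setminus R_0,\qquad Z=C\cup R_0.
\]
Then $Z\subseteq\overline A$ is a union of two independent sets, and $C\cup R=Z\cup R_1$.
For $b\in A$, write $\sigma(b)=N(b)\cap Z$, and for $B\subseteq A$, write $\sigma(B)=\bigcup_{b\in B}\sigma(b)$.
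An \emph{intruder} is a vertex $b\in A$ with $\sigma(b)\ne\emptyset$.
A set of intruders is \emph{scattered} if it is independent and no vertex of $S$ has two neighbors in it.

\medskip\noindent\emph{Construction.}
Start with $U_0=V\setminus\Gamma(R_1)$ and $Z_0=\emptyset$.
In round $j=1,2,\dots$, a \emph{candidate} is a scattered set $B\subseteq U_{j-1}$ of size $t$ such that $\sigma(b)\not\subseteq Z_{j-1}$ for every $b\in B$.
If there is no candidate, we stop.
Otherwise we do the following.
\begin{enumerate}
\item Choose a candidate $B_j$ minimizing $|Z_{j-1}\cup\sigma(B_j)|$, and put $Z_j=Z_{j-1}\cup\sigma(B_j)$.
\item Choose an inclusion-maximal independent set $X_j\subseteq(U_{j-1}\cap\overline A)\setminus\Gamma(S)$ such that every vertex of $X_j$ has exactly one neighbor in $B_j$, and these neighbors are distinct.
Put $B_j'=B_j\setminus\Gamma(X_j)$.
\item For every $b\in B_j'$, choose $g_j(b)\in\sigma(b)\setminus Z_{j-1}$.
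Let $P_j$ be the set of chosen vertices.
\item Put
\[
D_j=\bigcup_{b\in B_j'}\ \bigcup_{b'\in B_j\setminus\{b\}}N(b)\cap N(b'),
\qquad
U_j=U_{j-1}\setminus\big(D_j\cup\Gamma(P_j\cup X_j)\big).
\]
\end{enumerate}
The set $X_j$ and its neighbors in $B_j$ form an induced matching across the cut.
Hence $|X_j|\le k$ and $|B_j'|=t-|X_j|\ge2k+1$.
Note also that every vertex of $U_j$ has at most one neighbor in $B_j'$.

\medskip\noindent\emph{Claim 1. At most $2k$ rounds are completed.}

Suppose that $2k+1$ rounds are completed.
For $j=2k+1,2k,\dots,1$, choose $b_j\in B_j'$ adjacent to none of the vertices already chosen.
This is possible because there are at most $2k$ such vertices, all of them lie in $U_j$, and $|B_j'|\ge2k+1$.
Let $z_j=g_j(b_j)$, which is adjacent to $b_j$.
If $h>j$, then $b_h\in U_j$, so $b_h$ is not adjacent to $z_j$.
If $h<j$, then $\sigma(b_h)\subseteq Z_{j-1}$, so again $b_h$ is not adjacent to $z_j$.
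In particular, the vertices $b_j$ are distinct, and so are the vertices $z_j$.
One of the independent sets $C$ and $R_0$ contains $k+1$ of the vertices $z_j$.
The corresponding edges $b_jz_j$ contradict $\simv(A)\le k$.
This proves Claim~1.

\medskip
Let $\ell\le2k$ be the number of completed rounds, and define
\[
U=U_\ell,\qquad F=\bigcup_{j=1}^{\ell}(B_j'\cup P_j\cup X_j),\qquad R'=R_1\cup F.
\]
Each round contributes at most $2t$ vertices to $F$, so $|F|\le f$.
The container $U$ has order $s_2+f+2kt^2=p-8kK$.
A vertex of $S$ has no neighbor in $R_1$, $P_j$, or $X_j$, and it has at most one neighbor in each $B_j$.
Therefore $S\subseteq U$.

\medskip\noindent\emph{Claim 2. Every scattered set $B\subseteq U$ has size at most $3k(2k+1)$.}

Define the level of $b\in B$ as the least $j\in\{1,\dots,\ell\}$ with $\sigma(b)\subseteq Z_j$, or as $\ell+1$ if there is no such $j$.
Suppose that a set $B^*\subseteq B$ consists of $t$ vertices of the same level $j$.
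Then $B^*$ is a candidate in round $j$, so $j\le\ell$.
Since $B^*\subseteq U_j$, the set $\sigma(B^*)$ avoids $P_j$, which is a nonempty subset of $Z_j\setminus Z_{j-1}$.
Hence $Z_{j-1}\cup\sigma(B^*)$ is a proper subset of $Z_j$, contradicting the choice of $B_j$.
Thus each of the at most $2k+1$ levels has at most $t-1=3k$ vertices.
This proves Claim~2.

\medskip\noindent\emph{Claim 3. We have $(U\cap\overline A)\setminus\Gamma(S)=\overline A\setminus\Gamma(S\cup R')$.}

Since $D_j\subseteq\Gamma(B_j')$, every vertex outside $U$ has a neighbor in $R'$.
This gives the inclusion $\supseteq$.
Conversely, let $v\in(U\cap\overline A)\setminus\Gamma(S)$.
It has no neighbor in $R_1$, $P_j$, or $X_j$, for any $j$.
Suppose that it has a neighbor $b\in B_j'$.
As $v\notin D_j$, this is its only neighbor in $B_j$.
As $b\notin\Gamma(X_j)$, we have $v\notin X_j$, and $X_j\cup\{v\}$ satisfies all the requirements of step~2.
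This contradicts the maximality of $X_j$, and proves Claim~3.

\medskip\noindent\emph{Claim 4. The triple $(\overline A,S,R')$ is a subproblem.}

A vertex of $S$ has at most one neighbor in each $B_j'$ and no other neighbors in $R'$.
This gives (a).

For (b), let the vertices of $R'\cap R$ keep their colors.
Every other vertex of $R'$ lies in $U_0$ or in $C$, so it has at most $2k$ neighbors in $R_1$.
It also has at most $f-1$ neighbors in $F$.
Its degree in $G[R']$ is therefore less than $\chi$, and the coloring extends greedily.

For (c), recall that $|R_0|\ge|R\setminus A|/\chi$.
Hence
\begin{align*}
|R'\cap\overline A|&\le(1-1/\chi)s_2+f=s_1,\\
|R'|&\le(1-1/\chi)|R|+|R\cap A|/\chi+f\le s_2-(s_2-s_1)/\chi+f=s_2.
\end{align*}
This proves Claim~4.

\medskip
Let $S'$ be the $i$-solution of $(\overline A,S,R')$, and let $J=S\cup S'$.
By Claim~3,
\begin{equation}\label{eq:other}
S'=\opt\big((U\cap V_i\cap\overline A)\setminus\Gamma(S)\big).
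\end{equation}
In particular, $J$ is an independent subset of $U\cap V_i$.
Let $J'\subseteq U\cap V_i$ be independent.
For every component $X$ of $G[J\sd J']$, all neighbors in $J$ of the vertices of $X\cap J'$ belong to $X$.
Thus $J\sd X$ is independent.
We count the components $X$ won by $J'$.

At most $k$ components meet both $A$ and $\overline A$, because one crossing edge from each of them gives an induced matching.

No won component is contained in $\overline A$, since $S'\sd X$ would then contradict~\eqref{eq:other}.

Finally, suppose that a won component $X$ is contained in $A$.
If $X\cap J'$ contained no intruder, then $S\sd X$ would be an independent subset of $(A\cap V_i)\setminus\Gamma(Z\cup R_1)$ heavier than $S$, which is impossible.
So we can choose an intruder from $X\cap J'$ for every such $X$.
The chosen vertices lie in $U$ and are pairwise nonadjacent.
Their neighborhoods in $S$ lie in different components, so they form a scattered set.
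By Claim~2, there are at most $3k(2k+1)$ of them.

Altogether, $J'$ wins at most $k+3k(2k+1)=K$ components.
\end{proof}

\subsection{Putting the algorithm together}

For a family $\FF$ of independent sets and $U\in\UU$, let $\Select_U(\FF)$ consist of the sets $J\in\FF$ such that $J\subseteq U$ and no $J'\in\FF$ with $J'\subseteq U$ wins more than $K$ components against $J$.
The algorithm is as follows.
\begin{enumerate}
\item Set $\PP=\{\emptyset\}$.
\item For $i=1,\dots,n$, perform \emph{stage $i$}: add $\{v_i\}$ to $\PP$, and then repeat $n$ times the update
\[
\PP\ \leftarrow\ \PP\ \cup\ \bigcup_{U\in\UU}\Select_U\big(\Mix(\Mix(\PP))\big).
\]
\item Return the heaviest member of $\Mix(\PP)$.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Sets are never removed from $\PP$, and during stage $i$ all members of $\PP$ are independent subsets of $V_i$.
Call a set \emph{covered} if it is contained in a member of $\PP$.
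We prove by induction on $i$ that after stage $i$ the $i$-solution of every subproblem is covered.
For $i=0$, all these solutions are empty.

Let $i\ge1$.
If $v_i\notin A$, then the $i$-solution of a subproblem with side $A$ equals its $(i-1)$-solution, so it is covered throughout stage $i$.
For sides $A$ containing $v_i$, we show by induction on $|A|$ that all $i$-solutions are covered after $|A|-1$ updates.
If $A=\{v_i\}$, this holds because $\{v_i\}\in\PP$.

Let $|A|\ge2$, let $S$ be the $i$-solution of a subproblem with side $A$, and consider $\PP$ after $|A|-2$ updates.
By Lemma~\ref{lem:combine}(i), $S$ is the union of two $i$-solutions for smaller sides, and both are covered.
By Lemma~\ref{lem:combine}(ii), some $L\in\Mix(\PP)$ contains $S$.
Take $U$ and $S'$ from Lemma~\ref{lem:complete}.
Since $v_i\notin\overline A$, the set $S'$ is contained in some $M\in\PP\subseteq\Mix(\PP)$.

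The set $J=S\cup S'$ is resilient in $U\cap V_i$, and hence also in $(L\cup M)\cap U$.
By Lemma~\ref{lem:extract}, there is a container $U'$ of order $8kK$ such that
\[
J=\opt\big((L\cup M)\cap U\cap U'\big).
\]
As $U\cap U'\in\UU$, we get $J\in\Mix(\Mix(\PP))$.
Since $J$ is resilient in $U\cap V_i$, it is retained by $\Select_U$.
So the next update covers $S$.
This completes both inductions.

Now let $I=\opt(V)$, and let $A$ be any side.
Then $I\cap A$ is the $n$-solution of $(A,I\setminus A,\emptyset)$, and $I\setminus A$ is the $n$-solution of $(\overline A,I\cap A,\emptyset)$.
Thus $I\subseteq M\cup M'$ for some $M,M'$ in the final pool.
Therefore $I=\opt(M\cup M')\in\Mix(\PP)$, and the algorithm returns $I$.

It remains to bound the running time.
Every component of $G[J\sd J']$ is won by one of $J$ and $J'$.
Hence any two members of $\Select_U(\FF)$ differ in at most $2K$ components, and Lemma~\ref{lem:packing} gives $|\Select_U(\FF)|\le(nr)^{\OO(k^4)}$ for every $\FF$.
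There are $n^2$ updates, so at all times
\[
|\PP|\le1+n+n^2\,|\UU|\,(nr)^{\OO(k^4)}=n^{\OO(k^6)}r^{\OO(k^4)}.
\]
Each update, and the last step, takes time polynomial in $n$, $|\UU|$, and $|\PP|$.
\end{proof}

\section{Consequences for o-mim-width and sim-width}\label{sec:consequences}

\subsection{Bounding the independence rank}

Call an independent set $S\subseteq A$ \emph{shattered} if every subset of $S$ equals $S\cap\Gamma(J)$ for some independent set $J\subseteq\overline A$.
The next lemma follows the linear-algebraic proof of the Sauer--Shelah lemma; see~\cite{FP}.

\begin{lemma}\label{lem:rank}
If every shattered independent subset of $A$ has size at most $d$, then $\rk(A)\le(n+1)^d$.
\end{lemma}

\begin{proof}
Consider the $0/1$ matrix recording whether $I\cup J$ is independent.
For $a\in A$, let $y_a$ be the function on its columns with $y_a(J)=0$ if $a\in\Gamma(J)$ and $y_a(J)=1$ otherwise.
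The row of $I$ is $\prod_{a\in I}y_a$.
If $|I|>d$, then some $P\subseteq I$ is not of the form $I\cap\Gamma(J)$.
Thus
\[
\prod_{a\in I\setminus P}y_a\prod_{a\in P}(1-y_a)=0
\]
on every column.
Expanding this identity expresses the row of $I$ as a linear combination of the rows of proper subsets of $I$.
By induction, the rows of sets of size at most $d$ span the row space.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take a decomposition of o-mim-width at most $k$.
Its sim-width is at most $k$ as well.
For each cut, choose the side $A$ with $\umim(A)\le k$.
If $S\subseteq A$ is shattered, then for every $a\in S$ some vertex of $\overline A$ has $a$ as its only neighbor in $S$.
Hence $|S|\le k$.
Lemma~\ref{lem:rank} gives $\rk(A)=\rk(\overline A)\le(n+1)^k$, and Theorem~\ref{thm:general} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sim}]
Let $\simv(A)\le k$, and let $S\subseteq A$ be a shattered independent set of size $d$.
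By Lemma~\ref{lem:dom}, every subset of $S$ is a union of at most $k$ sets of the form $S\cap N(v)$.
Hence $2^d\le(n+1)^k$, that is, $d=\OO(k\log n)$.
If the VC-dimension is at most $c$, then the Sauer--Shelah lemma bounds the number of distinct sets $S\cap N(v)$ by $(d+1)^c$.
Then $2^d\le(d+2)^{ck}$, so $d=\OO(ck\log(2ck))$.
Both statements now follow from Lemma~\ref{lem:rank} and Theorem~\ref{thm:general}.
\end{proof}

\subsection{Other problems}

A graph is \emph{$d$-degenerate} if its vertices can be ordered so that each has at most $d$ earlier neighbors.
The $1$-degenerate graphs are the forests.
We use the fact that a digraph of maximum out-degree $h$ has a proper coloring with $2h+1$ colors, since its underlying graph is $2h$-degenerate.

\begin{proof}[Proof of Corollary~\ref{cor:problems}]
In both reductions below, we build a graph $H$ by replacing each vertex $v$ of $G$ with a clique of labeled copies of $v$, each of weight $w(v)$.
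Copies of distinct vertices can be adjacent only if the vertices are adjacent in $G$.
A decomposition of $G$ gives a decomposition of $H$ by replacing each leaf with a binary tree on its copies.
Every new cut has a side that is a clique, and this side has $\umim$-value at most one.
To apply Theorem~\ref{thm:main}, it therefore suffices to bound $\umim(\widehat A)$ in $H$ whenever $\umim(A)\le k$ in $G$, where $\widehat A$ is the set of copies of vertices of $A$.

Let $x_1,\dots,x_m\in\widehat A$ and $y_1,\dots,y_m\notin\widehat A$ witness $\umim(\widehat A)=m$.
Let $x_i$ be a copy of $a_i$, and let $y_i$ be a copy of $b_i$.
The vertices $a_i$ are distinct, and $a_ib_i\in E$ for every $i$.

\medskip\noindent\emph{List homomorphisms.}
Delete the vertices with empty lists, which does not increase the o-mim-width.
The copies of $v$ are the pairs $(v,c)$ with $c$ in the list of $v$.
For $uv\in E$, make $(u,c)$ and $(v,c')$ adjacent if $cc'\notin E(F)$.
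The independent sets of $H$ correspond to the list homomorphisms from induced subgraphs of $G$ to $F$.

Let $q=|V(F)|$.
At least $m/q^2$ indices $i$ have the same pair of labels on $(x_i,y_i)$.
For these indices, the vertices $a_i$ are pairwise nonadjacent because $F$ is loopless, and $a_ib_j\in E$ holds exactly when $i=j$.
Hence $m\le q^2k$.

\medskip\noindent\emph{Degenerate subgraphs.}
The copies of $v$ are the triples $(v,P,\rho)$ with $P\subseteq N(v)$, $|P|\le d$, and $\rho\in\{1,\dots,n\}$.
For $uv\in E$, make $(u,P,\rho)$ and $(v,Q,\tau)$ adjacent unless
\[
(v\in P\text{ and }\tau<\rho)\qquad\text{or}\qquad(u\in Q\text{ and }\rho<\tau).
\]
Ordering an independent set of $H$ by the last coordinate shows that its underlying vertices induce a $d$-degenerate graph.
Conversely, given an induced $d$-degenerate subgraph, label each vertex by its earlier neighbors and its position in a degeneracy ordering.
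This gives an independent set of $H$ of the same weight.

Write $x_i=(a_i,P_i,\rho_i)$ and $y_i=(b_i,Q_i,\tau_i)$.
For $i\ne j$, draw an arc from $j$ to $i$ if $a_i\in P_j\cup Q_j$.
The out-degrees are at most $2d$, so some set $\Lambda$ of at least $m/(4d+1)$ indices spans no arc.
For distinct $i,j\in\Lambda$, the nonadjacency of $x_i$ and $x_j$ gives $a_ia_j\notin E$, and the nonadjacency of $x_i$ and $y_j$ gives
\begin{equation}\label{eq:deg}
a_ib_j\in E\quad\Longrightarrow\quad b_j\in P_i\ \text{ and }\ \tau_j<\rho_i.
\end{equation}

The vertices $b_i$ with $i\in\Lambda$ are distinct.
Indeed, if $b_i=b_j$ with $i\ne j$, then~\eqref{eq:deg} gives $b_i\in P_i$ and $\tau_j<\rho_i$.
Since $x_i$ and $y_i$ are adjacent, we have $\rho_i\le\tau_i$.
So $\tau_j<\tau_i$, and by symmetry $\tau_i<\tau_j$, a contradiction.

Now, for distinct $i,j\in\Lambda$, draw an arc from $i$ to $j$ if $b_j\in P_i$.
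The out-degrees are at most $d$, so some subset of $\Lambda$ of size at least $|\Lambda|/(2d+1)$ spans no arc.
On this subset, \eqref{eq:deg} shows that $a_ib_j\in E$ exactly when $i=j$.
Therefore $m\le(4d+1)(2d+1)k$.

For $d=1$, the graph $H$ has at most $n^3$ vertices and o-mim-width at most $15k$.
Since feedback vertex sets are the complements of the vertex sets of induced forests, \textsc{Weighted Feedback Vertex Set} is solved in time $n^{\OO(k^6)}$.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

We have shown that the existence of a decomposition of bounded o-mim-width is enough to solve \MWIS{} and \textsc{Weighted Feedback Vertex Set} in polynomial time.
Thus one algorithm covers tree-independence number, mim-width, and their common generalization, whether or not decompositions for the latter two can be approximated.

We have not proved a polynomial running time for all graphs of bounded sim-width.
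Theorem~\ref{thm:general} shows that a positive answer to a question about a single cut would be enough: is there a function $g$ such that $\simv(A)\le k$ implies $\rk(A)\le n^{g(k)}$?
The algorithm would need no change, as the rank enters only through Lemma~\ref{lem:packing}.

We have not optimized the exponent.
With a decomposition of o-mim-width $k$, the running time is $n^{\OO(k)}$~\cite{BKR}, and for tree-independence number a linear exponent is possible without one~\cite{DFGKM}.
Can the exponent in Theorem~\ref{thm:main} be made linear in $k$?

Finally, our algorithm depends on optimization in bipartite graphs, where the corresponding counting problem is hard.
Can independent sets be counted exactly in polynomial time on graphs of bounded o-mim-width when no decomposition is given?

\begin{thebibliography}{99}

\bibitem{AOT}
C.~C. Aggarwal, J.~B. Orlin, and R.~P. Tai.
Optimized crossover for the independent set problem.
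\emph{Operations Research} 45, 1997.

\bibitem{BN}
E.~Balas and W.~Niehaus.
Finding large cliques in arbitrary graphs by bipartite matching.
In \emph{Cliques, Coloring, and Satisfiability}, DIMACS Series 26, 1996.

\bibitem{BV}
R.~Belmonte and M.~Vatshelle.
Graph classes with structured neighborhoods and algorithmic applications.
\emph{Theoretical Computer Science} 511, 2013.

\bibitem{BBD}
B.~Bergougnoux, \'E.~Bonnet, and J.~Duron.
Mim-width is paraNP-complete.
arXiv:2501.05638, 2025.

\bibitem{BKR}
B.~Bergougnoux, T.~Korhonen, and I.~Razgon.
New width parameters for independent set: One-sided-mim-width and neighbor-depth.
In \emph{WG 2023}. arXiv:2302.10643.

\bibitem{BTV}
B.-M. Bui-Xuan, J.~A. Telle, and M.~Vatshelle.
Fast dynamic programming for locally checkable vertex subset and vertex partitioning problems.
\emph{Theoretical Computer Science} 511, 2013.

\bibitem{DFGKM}
C.~Dallard, F.~V. Fomin, P.~A. Golovach, T.~Korhonen, and M.~Milani\v{c}.
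Computing tree decompositions with small independence number.
In \emph{ICALP 2024}.

\bibitem{DMS}
C.~Dallard, M.~Milani\v{c}, and K.~\v{S}torgel.
Treewidth versus clique number. II. Tree-independence number.
\emph{Journal of Combinatorial Theory, Series B} 164, 2024.

\bibitem{DHS}
M.~Dietzfelbinger, J.~Hromkovi\v{c}, and G.~Schnitger.
A comparison of two lower-bound methods for communication complexity.
\emph{Theoretical Computer Science} 168, 1996.

\bibitem{DLN}
M.~Dupr\'e la Tour, M.~Lafond, and N.~Ndiaye.
On the hardness of recognizing graphs of small mim-width and its variants.
arXiv:2512.06186, 2025.

\bibitem{FP}
P.~Frankl and J.~Pach.
On the number of sets in a null $t$-design.
\emph{European Journal of Combinatorics} 4, 1983.

\bibitem{KKST}
D.~Y. Kang, O.~Kwon, T.~J.~F. Str{\o}mme, and J.~A. Telle.
A width parameter useful for chordal and co-comparability graphs.
\emph{Theoretical Computer Science} 704, 2017.

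\bibitem{RSV}
B.~Reed, K.~Smith, and A.~Vetta.
Finding odd cycle transversals.
\emph{Operations Research Letters} 32, 2004.

\bibitem{Vatshelle}
M.~Vatshelle.
\emph{New Width Parameters of Graphs}.
PhD thesis, University of Bergen, 2012.

\bibitem{deWolf}
R.~de Wolf.
Nondeterministic quantum query and communication complexities.
\emph{SIAM Journal on Computing} 32, 2003.

\bibitem{Yolov}
N.~Yolov.
Minor-matching hypertree width.
In \emph{SODA 2018}.

\end{thebibliography}

\end{document}
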